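\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Exact controllability of scalar conservation laws in several space dimensions, uniformly in the vanishing viscosity limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global exact controllability for viscous scalar conservation laws with a general flux, in any space dimension and in a time independent of the viscosity. The targets are constant states with non zero speed and, under a geometric condition, trajectories with finitely many viscous shocks and boundary layers. The controls are exponentially small and act on an arbitrarily small region.
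\end{abstract}

\section{Introduction}

This paper deals with the viscous conservation law
\begin{equation}\label{eq:claw}
\partial_t u+\Div f(u)=\eps\Delta u,\qquad t\in(0,T),\quad x\in\Omega,
\end{equation}
where $\Omega$ is a smooth bounded domain of dimension $d\geq1$, the flux $f$ belongs to $\mathcal C^2(\R;\R^d)$ and the viscosity $\eps>0$ is small.

The problem of \emph{uniform controllability} reads as follows. Given a bounded initial datum and a target, can one steer the solution exactly to the target, in a time and with controls which remain bounded as $\eps\to0$? The question is natural because entropy solutions of the inviscid equation are limits of solutions of \eqref{eq:claw}, see \cite{K}. It is not answered by the general theory of parabolic control, \cite{FI}, whose estimates blow up as $\eps\to 0$.

For linear equations the problem was raised by Coron and Guerrero, \cite{CG}, and the minimal times for their one dimensional model were recently found by Koike and Laheurte, \cite{KL}. Guerrero and Lebeau, \cite{GL}, treated Lipschitz velocities in any dimension, see also \cite{BP,EBBM,LL}. In \cite{CG,GL} a dissipation estimate compensates an observability constant of order $e^{C/\eps}$, and we follow this general scheme. Beyond the Lipschitz case, Laheurte, \cite{La}, studied the one dimensional Burgers equation linearized at a steady shock.

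For nonlinear equations, Glass and Guerrero, \cite{GG}, proved that the Burgers equation on an interval is globally and uniformly controllable to any non zero constant. L\'eautaud, \cite{Le}, extended this to constants with non zero speed and to fluxes with finitely many inflection points. In both works the dimension is one, the target is constant and the controls act at both endpoints, where they generate travelling waves. In several dimensions, Donadello and Perrollaz, \cite{DP}, obtained controllability to trajectories for $\eps=0$ by means of an exponentially weighted $L^1$ distance. They assume that the speeds $f'(\xi)$ lie in a common open half space for all $\xi$ in an interval containing the values of both the target and the initial datum. To our knowledge, the uniform problem for nonlinear fluxes has remained open for $d\geq2$.

We solve it here for every constant $k$ with $f'(k)\neq0$, with no other condition on the flux and no restriction on the size of the datum. The control is $e^{-1/\eps}$ close to $k$ and acts on an arbitrary open part of the boundary. We also reach non constant targets, which may contain shocks.

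Two difficulties have to be overcome. First, nothing is known about the speeds of the large states. We remove these states with an entropy whose balance involves the flux only near the boundary values, and we turn the resulting $L^1$ decay into a pointwise bound by averaging over translations. Second, near a shock the velocity of the linearized equation has a gradient of order $1/\eps$. Then \cite{GL} does not apply, and the estimates for bounded velocities, \cite{DFGZ}, only give the constant $e^{C/\eps^2}$, which the dissipation cannot compensate. We prove a Carleman estimate which recovers $e^{C/\eps}$ in the presence of layers, with no condition on their position.

\section{Definitions, notations and main results}

Throughout, $X$ is either $\R^d$ or a flat torus, and $\Omega\subset X$ is a connected, relatively compact open set with smooth non empty boundary and outer normal $\nu$. We write $\nabla$ for the gradient in $x$, $D=(\partial_t,\nabla)$, and $\|\cdot\|_p$ for the $L^p$ norm.

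\begin{definition}
Let $h\in L^\infty((0,T)\times\Omega)$. A \emph{solution} of
\begin{equation}\label{eq:source}
\partial_t u+\Div f(u)=\eps\Delta u+h
\end{equation}
is a bounded function $u\in\mathcal C^0([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$ which satisfies \eqref{eq:source} in the sense of distributions. When $h=0$ we call $u$ a \emph{trajectory}. The \emph{boundary values} of $u$ are its trace on $(0,T)\times\partial\Omega$.
\end{definition}

\begin{definition}
Let $I$ be a compact interval, possibly a point. The triple $(f,\Omega,I)$ satisfies the \emph{escape condition} if there exists $\phi\in\mathcal C^\infty(X)$ such that
\[
f'(\xi)\cdot\nabla\phi(x)<0\qquad\text{for all }(\xi,x)\in I\times\overline\Omega.
\]
\end{definition}

For a linear function $\phi$ this is the replacement condition of \cite{DP}, but here $I$ will only have to contain the boundary values of the target.

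For $I=\{k\}$ the condition holds if and only if no half line $x+\R^+f'(k)$ is contained in $\overline\Omega$. Indeed, $\phi$ would tend to $-\infty$ along such a half line. Conversely, if there is none, compactness provides $T_0>0$ and a smooth $\chi\geq0$ vanishing on $\overline\Omega$ such that $\int_0^{T_0}\chi(x+sf'(k))\,ds>0$ on $\overline\Omega$. One then takes $\phi(x)=-\int_0^{T_0}(T_0-s)\chi(x+sf'(k))\,ds$. In particular, for $X=\R^d$ the condition is just $f'(k)\neq0$.

The next definition describes the regularity required of non constant targets.

\begin{definition}\label{def:layer}
Let $J$ be a compact time interval, $L\geq1$ and $0<\eps\leq1$. A field $b\in\mathcal C^2(J\times\overline\Omega;\R^d)$ is \emph{$(\eps,L)$-layered} on $J$ if $|b|\leq L$ and there exist functions $s_1,\dots,s_N$ on $J\times\overline\Omega$, with $0\leq N\leq L$ and
\begin{equation}\label{eq:s}
\|s_j\|_{\mathcal C^3}\leq L,\qquad |s_j|+|\nabla s_j|\geq 1/L,
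\end{equation}
such that, setting $\rho_j=(1+s_j^2/\eps^2)^{-1}$, we have for all $Z\in\R^{1+d}$
\begin{equation}\label{eq:layer}
\eps|(Z\cdot D)b|\leq L\Big(\eps|Z|+\sum_j\rho_j^2\,|Z\cdot Ds_j|\Big),\qquad
\eps^2|\nabla\Div b|\leq L\Big(\eps+\sum_j\rho_j^2\Big).
\end{equation}
\end{definition}

\begin{example}
Let $f$ be $\mathcal C^3$, let the $s_j$ satisfy \eqref{eq:s}, and let
\[
v(t,x)=\mathsf U\big(t,x,s_1(t,x)/\eps,\dots,s_N(t,x)/\eps\big).
\]
Assume that, uniformly in $\eps$, the profile $\mathsf U(t,x,\sigma)$ is bounded in $\mathcal C^2$ and its first and second derivatives involving $\sigma_j$ are $O((1+|\sigma_j|)^{-4})$. By the chain rule, $f'(v)$ is layered with a constant independent of $\eps$. This is the usual form of solutions with viscous Lax shocks and non characteristic boundary layers. It includes the planar waves $\mathsf U((x\cdot e-c(t-T))/\eps)$ whose end states satisfy $f'(u_-)\cdot e>c>f'(u_+)\cdot e$ and, for $N=0$, all families bounded in $\mathcal C^2$. The surfaces $\{s_j=0\}$ may be curved, move, cross each other and meet $\partial\Omega$.
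\end{example}

Our first theorem concerns controllability to trajectories by an internal control.

\begin{thm}\label{th:main}
Assume that $(f,\Omega,I)$ satisfies the escape condition. Let $\omega\subset\Omega$ be a non empty open set and $L\geq1$. There exist $\eps_0,C_0>0$ such that the following holds whenever
\[
0<\eps\leq\eps_0,\qquad M\geq0,\qquad T\geq C_0(1+M).
\]
Let $v$ be a trajectory on $(0,T)$ with boundary values in $I$, such that $\|v(0)\|_\infty\leq M$ and $f'(v)$ is $(\eps,L)$-layered on $[T-1,T]$. Then for every $u_0$ with $\|u_0\|_\infty\leq M$ there exist a control $h$, vanishing outside $(T-1,T)\times\omega$, and a solution $u$ of \eqref{eq:source} with the same boundary values as $v$, such that
\[
u(0)=u_0,\qquad u(T)=v(T),\qquad \|h\|_\infty\leq e^{-1/\eps}.
\]
Moreover $|u-v|\leq e^{-1/\eps}$ on $(T-1,T)\times\Omega$.
\end{thm}

The second one is the multidimensional counterpart of \cite{GG,Le}.

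\begin{thm}\label{th:const}
Assume that $(f,\Omega,\{k\})$ satisfies the escape condition, that is $f'(k)\neq0$ if $X=\R^d$. Let $\Gamma$ be a non empty open subset of $\partial\Omega$. There exist $\eps_0,C_0>0$ such that for all $0<\eps\leq\eps_0$, $u_0\in L^\infty(\Omega)$ and $T\geq C_0(1+\|u_0\|_\infty)$ there is a trajectory $u$ with $u(0)=u_0$, $u(T)=k$ and
\[
u=k\ \text{ on }(0,T)\times(\partial\Omega\setminus\Gamma),\qquad |u-k|\leq e^{-1/\eps}\ \text{ on }(0,T)\times\Gamma.
\]
\end{thm}

The last one shows in which sense Theorem~\ref{th:const} is sharp.

\begin{thm}\label{th:neg}
Let $\alpha,T>0$ and $\eps_n\to0$. Let $u_n$ be uniformly bounded trajectories, with viscosity $\eps_n$, such that $u_n(0)=k+\alpha$ and $u_n(T)=k$.
\begin{enumerate}
\item[(a)] Suppose that the boundary values of $u_n$ converge uniformly to $k$, or that $(u_n)$ is bounded in $BV((0,T)\times\Omega_1)$ for every $\Omega_1\Subset\Omega$. Then $\Omega$ contains no segment $x_0+[0,T]f'(k)$. In particular $f'(k)\neq0$.
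\item[(b)] If $f$ is bounded then $T\geq c\,\alpha$, where $c>0$ depends only on $f$ and $\Omega$.
\end{enumerate}
\end{thm}

\begin{remark}
For $\Omega\subset\R^d$ the conclusion of Theorem~\ref{th:const} therefore holds if and only if $f'(k)\neq0$. The linear growth of the time with the datum cannot be improved for general fluxes. We do not estimate $C_0$, so we do not improve the explicit times of \cite{GG,Le} for convex fluxes on an interval.
\end{remark}

\begin{remark}
Two questions are left open. We do not know whether (a) holds for $d\geq2$ under the sole $L^\infty$ bound. Nor do we know whether Theorem~\ref{th:main} holds for targets which are not layered. For those, Proposition~\ref{prop:sync} below gives an error $e^{-K/\eps}$ in $L^\infty$, with $K$ arbitrary.
\end{remark}

\section{Boundary conditions and viscous solutions}

We collect here the classical facts that we need. If $u$ and $v$ are trajectories, then $w=u-v$ solves
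\begin{equation}\label{eq:lin}
\partial_t w+\Div(cw)-\eps\Delta w=h
\end{equation}
with $h=0$ and
\[
c=c(u,v):=\int_0^1f'(v+s(u-v))\,ds.
\]
Kato's inequality for this equation takes the following form.

\begin{lemma}\label{lem:kato}
Let $c,h$ be bounded and let $w\in\mathcal C^0([0,T];L^2)\cap L^2(0,T;H^1)$ solve \eqref{eq:lin}. Let $\zeta\in\mathcal C^2([0,T]\times\overline\Omega)$ be non negative. If $w\leq0$ on $(0,T)\times\partial\Omega$, or if $\zeta$ vanishes near $[0,T]\times\partial\Omega$, then for $s\leq t$
\[
\Big[\int_\Omega w^+\zeta\Big]_s^t\leq\int_s^t\!\!\int_\Omega \Big(w^+(\partial_t\zeta+c\cdot\nabla\zeta+\eps\Delta\zeta)+h^+\zeta\Big).
\]
\end{lemma}

\begin{proof}
Test \eqref{eq:lin} with $\zeta\min(w^+/\tau,1)\in L^2(0,T;H^1_0)$ and drop the term containing $|\nabla w|^2$, which has the good sign. The term $\tau^{-1}\iint_{\{0<w<\tau\}}\zeta w\,c\cdot\nabla w$ tends to zero with $\tau$. In the limit, use $-\int\nabla w^+\cdot\nabla\zeta=\int w^+\Delta\zeta$.
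\end{proof}

The choice $\zeta=1$ gives the comparison principle for trajectories. Given a trajectory $v$ and $u_0\in L^\infty(\Omega)$, there is a unique trajectory with initial datum $u_0$ and the boundary values of $v$. Indeed, for a globally Lipschitz flux this is standard parabolic theory applied to $u-v$, see \cite{Li}, and the general case follows by truncating $f$ and comparing with constants.

The next statement is the local boundedness theorem for subsolutions, see \cite{AS} and \cite[Chapter~VI]{Li}, written after the scaling $(t,x)\mapsto(t/\eps,x/\eps)$ which makes the viscosity equal to one.

\begin{thm}\label{th:moser}
Let $y\geq0$ belong to $L^\infty_tL^2_x\cap L^2_tH^1_x$ on the cylinder $\mathcal Z=(t_0-\eps,t_0)\times B(x_0,\eps)$ and satisfy there
\[
\partial_ty+\Div(cy)+\tilde c\cdot\nabla y-\eps\Delta y\leq h_0,
\]
where $|c|+|\tilde c|\leq c_0$ and $h_0\geq0$ is a constant. Then
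\[
y\leq C(d,c_0)\Big(\eps^{-d-1}\iint_{\mathcal Z}y+\eps h_0\Big)\qquad\text{a.e. in }(t_0-\eps/2,t_0)\times B(x_0,\eps/2).
\]
\end{thm}

Suppose that $w$ solves \eqref{eq:lin} and vanishes on the boundary. By Lemma~\ref{lem:kato}, the extension of $|w|$ by zero is a subsolution on $X$ with $h_0=\|h\|_\infty$, and $\|w(t)\|_1\leq\|w(s)\|_1+(t-s)|\Omega|\,\|h\|_\infty$. Hence, for $\eps\leq1$,
\begin{equation}\label{eq:sup}
\|w(t)\|_\infty\leq C\eps^{-d}\big(\|w(s)\|_1+(t-s)\|h\|_\infty\big)\qquad\text{if }t\geq s+1,
\end{equation}
where $C$ depends only on $\Omega$ and on a bound for $c$.

Finally we recall the auxiliary function of Fursikov and Imanuvilov, \cite[Lemma~1.1]{FI}. Its construction, which moves the critical points of a Morse function, is the same for a domain of the torus.

\begin{thm}\label{th:FI}
For any non empty open set $\omega_0\Subset\Omega$ there exists $\eta\in\mathcal C^\infty(\overline\Omega)$ such that $\eta>0$ in $\Omega$, $\eta=0$ on $\partial\Omega$ and $\nabla\eta\neq0$ on $\overline\Omega\setminus\omega_0$. In particular $\partial_\nu\eta<0$ on $\partial\Omega$.
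\end{thm}

\section{Proof of the controllability results}

Write $I=[A,B]$. By compactness, and after replacing $\phi$ with an increasing affine function of itself, we can find small numbers $\delta,r\in(0,1)$, a constant $\Phi$ and a smooth relatively compact open set $\Omega'\supset\overline\Omega+\overline B(0,r)$ such that
\begin{equation}\label{eq:phi}
1\leq\phi\leq\Phi,\qquad f'(\xi)\cdot\nabla\phi\leq-2\qquad\text{on }\overline{\Omega'},\text{ for all }\xi\in I_\delta:=[A-\delta,B+\delta].
\end{equation}
We fix $\eps_1\in(0,1]$ such that $\eps_1|\Delta\phi|\leq1$ on $\Omega'$.

\begin{lemma}\label{lem:absorb}
There exists $C_1$ such that, for $\eps\leq\eps_1$, every trajectory $u$ with boundary values in $I$ and $\|u(0)\|_\infty\leq M$ takes its values in $I_\delta$ for $t\geq C_1(1+M)$.
\end{lemma}

\begin{proof}
We prove the upper bound. The lower one follows by considering $-u$ and the flux $\xi\mapsto-f(-\xi)$.

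Suppose that $u(0)\leq B+m$ with $m\geq\delta$. Let $U$ be the trajectory in $\Omega'$ with initial datum $B+m$ and boundary value $B$, so that $B\leq U\leq B+m$. Set $y=\min(U-B,\delta)$ and
\[
\mathcal J(t)=\int_{\Omega'}\Big(\phi\,(U-B)+(\Phi-\phi)(U-B-\delta)^+\Big)=\int_{\Omega'}\Big(\phi\,y+\Phi\,(U-B-\delta)^+\Big).
\]
Then $\int(U-B)\leq\mathcal J\leq\Phi\int(U-B)$. We apply Lemma~\ref{lem:kato} in $\Omega'$ to $U-B$ with the weight $\phi$, and to $U-B-\delta$ with the weight $\Phi-\phi$. In the sum the values of $f$ above $B+\delta$ cancel, and \eqref{eq:phi} gives
\[
\mathcal J(t)-\mathcal J(s)\leq\int_s^t\!\!\int_{\Omega'}\Big(\big(f(B+y)-f(B)\big)\cdot\nabla\phi+\eps y\Delta\phi\Big)\leq-\int_s^t\!\!\int_{\Omega'}y.
\]
Since $y\geq\frac\delta m(U-B)$, we have $\mathcal J'\leq-\frac{\delta}{\Phi m}\mathcal J$ in the sense of distributions. Thus
\[
\int_{\Omega'}(U(t)-B)\leq\Phi\,|\Omega'|\,m\,e^{-\delta t/(\Phi m)}.
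\]

For $|x'|<r$ the function $U(t,x+x')$ is a trajectory in $\Omega$ which dominates $u$ initially and on the boundary, hence everywhere. Averaging over $x'$ we obtain
\[
u(t,x)-B\leq\frac1{|B(0,r)|}\int_{\Omega'}(U(t)-B)\leq\frac{\Phi\,|\Omega'|}{|B(0,r)|}\,m\,e^{-\delta t/(\Phi m)}.
\]
So $u\leq B+m/2$ for $t\geq Cm$, with $C$ independent of $m$ and $\eps$. We use this successively with $m=m_0,m_0/2,\dots$, starting from $m_0=M+|B|+1$ and stopping when $m<\delta$. The total time is at most $2Cm_0$.
\end{proof}

The next proof uses the weighted distance of \cite{DP}, with an exponent of order $1/\eps$.

\begin{proposition}\label{prop:sync}
For every $K>0$ there exists $C_K\geq C_1$ with the following property. If $\eps\leq\eps_1$ and $u,v$ are trajectories with the same boundary values, lying in $I$, and with initial data bounded by $M$, then
\[
\|u(t)-v(t)\|_\infty\leq e^{-K/\eps}\qquad\text{for }t\geq C_K(1+M).
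\]
\end{proposition}

\begin{proof}
For $t\geq t_1:=C_1(1+M)$ both trajectories take values in $I_\delta$. Hence $c=c(u,v)$ is bounded independently of $M$ and $c\cdot\nabla\phi\leq-2$. Choose $\gamma>0$ with $\gamma|\nabla\phi|^2\leq1/2$ on $\Omega$ and set $\zeta=e^{\gamma\phi/\eps}$. Then
\[
c\cdot\nabla\zeta+\eps\Delta\zeta=\frac\gamma\eps\big(c\cdot\nabla\phi+\eps\Delta\phi+\gamma|\nabla\phi|^2\big)\zeta\leq-\frac{\gamma}{2\eps}\,\zeta.
\]
By Lemma~\ref{lem:kato} applied to $\pm(u-v)$, the function $e^{\gamma t/(2\eps)}\int_\Omega|u-v|\zeta$ is non increasing for $t\geq t_1$. Together with \eqref{eq:sup} this gives, for $s\geq0$,
\[
\|(u-v)(t_1+s+1)\|_\infty\leq C\eps^{-d}\|(u-v)(t_1+s)\|_1\leq C\eps^{-d}\,|\Omega|\,|I_\delta|\,e^{\gamma(\Phi-s/2)/\eps}.
\]
The right hand side is at most $e^{-K/\eps}$ as soon as $s$ exceeds a constant independent of $\eps$ and $M$.
\end{proof}

We turn to observability. Our Carleman weight is that of \cite{FI}, to which we add a smoothed convex corner along each layer. Weights with a corner are classical for discontinuous diffusion coefficients, see \cite{DOP,LR}. Here the gradient of the weight may be tangent to a layer, and the positivity produced by the corner then degenerates. It is restored in Step~4 by an uncertainty inequality.

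\begin{proposition}\label{prop:obs}
Let $\omega_0\Subset\Omega$ be a non empty open set and $L\geq1$. There exists $C$ such that the following holds for $0<\eps\leq1$. If $b$ is $(\eps,L)$-layered on $[0,1]$ and $\beta$ is a measurable field with $|\beta|\leq\sqrt\eps$, then every solution $\varphi\in\mathcal C^0([0,1];L^2)\cap L^2(0,1;H^1_0)$ of
\[
\partial_t\varphi+(b+\beta)\cdot\nabla\varphi-\eps\Delta\varphi=0
\]
satisfies $\|\varphi(1)\|_2\leq e^{C/\eps}\|\varphi\|_{L^2((1/2,1)\times\omega_0)}$.
\end{proposition}

\begin{proof}
Unless otherwise stated, double integrals, scalar products and norms are taken on $(\frac12,1)\times\Omega$. There $\varphi\in H^1_tL^2_x\cap L^2_tH^2_x$ by parabolic regularity. A vector $\xi\in\R^d$ is identified with $(0,\xi)\in\R^{1+d}$.

\medskip\noindent\textbf{Step 1. The weight.}
Let $G(\sigma)=\int_0^\sigma\arctan$, so that
\[
|G'|\leq\pi/2,\qquad G''(s_j/\eps)=\rho_j\leq1,\qquad|G'''(s_j/\eps)|\leq2\rho_j^{3/2}.
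\]
With $\eta$ given by Theorem~\ref{th:FI} and constants $\mu\geq1$ and $\theta_0$ to be chosen, set
\[
\theta=e^{\mu\eta}+\sum_j\eps\,G(s_j/\eps)-\theta_0.
\]
The sum is bounded in $\mathcal C^1$ independently of $\eps$, and
\begin{equation}\label{eq:hess}
D^2\theta=H+\frac1\eps\sum_j\rho_j\,Ds_j\otimes Ds_j,\qquad H:=D^2e^{\mu\eta}+\sum_jG'(s_j/\eps)D^2s_j.
\end{equation}
There is $C_*$, independent of $\mu$ and $\eps$, such that for $\xi\in\R^d$
\[
H(\xi,\xi)\geq\mu e^{\mu\eta}\big(\mu(\nabla\eta\cdot\xi)^2-C_*|\xi|^2\big),\qquad
\Big|\frac{\nabla\theta}{\mu e^{\mu\eta}}-\nabla\eta\Big|\leq\frac{C_*}\mu.
\]
Let $\kappa=(2C_*+1)\mu e^{\mu\eta}$. Since $|\nabla\eta|$ is bounded from below outside $\omega_0$, we can fix $\mu$ so large that
\begin{equation}\label{eq:convex}
\begin{aligned}
2H(\xi,\xi)+\kappa|\xi|^2&\geq|\xi|^2&&\text{in }\overline\Omega,\text{ for all }\xi\in\R^d,\\
2H(\nabla\theta,\nabla\theta)-\kappa|\nabla\theta|^2&\geq1&&\text{in }\overline\Omega\setminus\omega_0,\\
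\partial_\nu\theta&\leq-1&&\text{on }\partial\Omega.
\end{aligned}
\end{equation}
We then fix $\theta_0$, independent of $\eps$, such that $\theta\leq-1$. For $\lambda\geq L$ we put
\[
\Lambda(t)=\frac{\lambda}{(t-\frac12)(1-t)},\qquad\psi=\Lambda\theta.
\]
From now on the constants depend only on $\Omega,\omega_0,L$, and not on $\eps$ or $\lambda$. The quantities $\theta$, $D\theta$, $H$ are bounded, and
\begin{equation}\label{eq:Lambda}
\Lambda\geq\lambda,\qquad|\Lambda'|\leq C\Lambda^2/\lambda,\qquad|\Lambda''|\leq C\Lambda^3/\lambda^2.
\end{equation}

\medskip\noindent\textbf{Step 2. The conjugated equation.}
Let $z=e^{\psi/\eps}\varphi$ and $p=\eps\nabla z$. The factor $e^{\psi/\eps}$ vanishes to infinite order at $t=\frac12$ and $t=1$. We introduce
\[
a=b+2\nabla\psi,\quad V=(1,a),\quad q=\partial_t\psi+b\cdot\nabla\psi+|\nabla\psi|^2,\quad m=\tfrac12\Div a+\Lambda\kappa,
\]
and
\[
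\mathcal Sz=-\eps^2\Delta z-qz,\qquad\mathcal Az=\eps(V\cdot Dz+mz).
\]
The equation for $\varphi$, multiplied by $\eps e^{\psi/\eps}$, becomes
\begin{equation}\label{eq:conj}
\mathcal Sz+\mathcal Az=\mathcal R:=\eps\big(\tfrac12\Div b+\Lambda\kappa\big)z-\beta\cdot(p-z\nabla\psi).
\end{equation}
Since $z=0$ on $\partial\Omega$, integrations by parts give
\begin{align*}
(-\eps^2\Delta z,\mathcal Az)&=\eps\iint\Big((p\cdot\nabla)a\cdot p+\Lambda\kappa|p|^2+\eps z\,\nabla m\cdot p\Big)-\frac\eps2\int_{1/2}^1\!\int_{\partial\Omega}a\cdot\nu\,|p|^2,\\
(-qz,\mathcal Az)&=\eps\iint\big(\tfrac12V\cdot Dq-\Lambda\kappa q\big)z^2.
\end{align*}
The boundary term is non negative, because $a\cdot\nu\leq L-2\Lambda\leq0$. Differentiating $q$ we find
\[
V\cdot Dq=D^2\psi(V,V)+(V\cdot D)b\cdot\nabla\psi.
\]
Therefore $(\mathcal Sz,\mathcal Az)\geq\iint(\mathcal I_1+\mathcal I_2)$, where
\begin{align*}
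\mathcal I_1&=\eps\Big(2D^2\psi(p,p)+\tfrac12D^2\psi(V,V)z^2+\Lambda\kappa(|p|^2-qz^2)\Big),\\
\mathcal I_2&=\eps(p\cdot\nabla)b\cdot p+\tfrac\eps2\,(V\cdot D)b\cdot\nabla\psi\,z^2+\eps^2z\,\nabla m\cdot p.
\end{align*}

\medskip\noindent\textbf{Step 3. Lower bound.}
We use the notations
\[
P^2=|p|^2+\Lambda^2z^2,\qquad g_j=V\cdot Ds_j,\qquad Y_j^2=4(p\cdot\nabla s_j)^2+g_j^2z^2,
\]
with $P,Y_j\geq0$, and
\[
E=\eps\iint\Lambda P^2,\qquad F=\sum_j\iint\Lambda\rho_jY_j^2,\qquad W=\sum_j\iint\rho_j^2P^2.
\]
We have $V=2\Lambda\nabla\theta+O(1)$ and $q=\Lambda^2|\nabla\theta|^2+O(\Lambda^2/\lambda)$. By \eqref{eq:hess} and \eqref{eq:Lambda},
\begin{align*}
D^2\psi(V,V)&=\Lambda D^2\theta(V,V)+2\Lambda'\,V\cdot D\theta+\Lambda''\theta\\
&=4\Lambda^3H(\nabla\theta,\nabla\theta)+\frac\Lambda\eps\sum_j\rho_jg_j^2+O(\Lambda^3/\lambda).
\end{align*}
Using also \eqref{eq:hess} for $D^2\psi(p,p)$, and then \eqref{eq:convex}, we obtain
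\[
\mathcal I_1\geq\eps\Lambda P^2+\frac\Lambda2\sum_j\rho_jY_j^2-C\eps\big(\lambda^{-1}+\mathbf 1_{\omega_0}\big)\Lambda^3z^2.
\]

Next, $m=\Lambda(\Delta\theta+\kappa)+\frac12\Div b$, so the second inequality in \eqref{eq:layer} yields
\[
\eps^2\nabla m=\Lambda\sum_jG'''(s_j/\eps)|\nabla s_j|^2\nabla s_j+O\Big(\eps\Lambda+\sum_j\rho_j^2\Big).
\]
We combine this with the first inequality in \eqref{eq:layer}, for $Z=p$ and $Z=V$, to get
\[
|\mathcal I_2|\leq C\eps P^2+C\sum_j\big(\rho_j^{3/2}Y_jP+\lambda^{-1}\rho_j^2P^2\big).
\]
Note that $\rho_j^{3/2}Y_jP\leq\lambda^{-1/2}(\Lambda\rho_jY_j^2+\rho_j^2P^2)$. Finally \eqref{eq:layer} and $|\beta|\leq\sqrt\eps$ give
\[
\mathcal R^2\leq C\eps P^2+C\lambda^{-2}\sum_j\rho_j^2P^2.
\]
By \eqref{eq:conj} we have $\|\mathcal Sz\|^2+2(\mathcal Sz,\mathcal Az)\leq\|\mathcal R\|^2$, and so
\begin{equation}\label{eq:almost}
\|\mathcal Sz\|^2+E+F\leq C\lambda^{-1/2}(E+F+W)+C\eps\int_{1/2}^1\!\int_{\omega_0}\Lambda^3z^2.
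\end{equation}

\medskip\noindent\textbf{Step 4. The mass in the layers.}
We claim that for $\lambda$ large
\begin{equation}\label{eq:W}
W\leq C\big(\|\mathcal Sz\|^2+E+F\big).
\end{equation}
The point is that $g_j$ increases across the $j$-th layer, so that $g_jz$ and $p\cdot\nabla s_j$ cannot both be small there. Indeed $g_j=\partial_ts_j+b\cdot\nabla s_j+2\Lambda\nabla\theta\cdot\nabla s_j$, and all the terms of the sum in \eqref{eq:hess} are non negative. With \eqref{eq:layer} this gives
\[
\eps\nabla s_j\cdot\nabla g_j\geq2\Lambda\rho_j|\nabla s_j|^4-C\eps\Lambda-C\sum_i\rho_i^2.
\]
Where $|\nabla s_j|<1/(2L)$ we have $\rho_j\leq4L^2\eps^2$, by \eqref{eq:s}. Hence everywhere
\begin{equation}\label{eq:incr}
\eps\nabla s_j\cdot\nabla g_j\geq\frac{\Lambda\rho_j}{8L^4}-C\eps\Lambda-C\sum_i\rho_i^2.
\end{equation}
The integral of $\eps\Div(\Lambda\rho_jg_jz^2\nabla s_j)$ vanishes, that is
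\[
\iint\Lambda\rho_jz^2\,\eps\nabla s_j\cdot\nabla g_j=-\iint\Lambda\,g_jz\,\Big(2\rho_j\,p\cdot\nabla s_j+\eps\Div(\rho_j\nabla s_j)\,z\Big).
\]
As $|s_j|\leq L$ we have $\eps\leq C\rho_j^{1/2}$, and so $|\eps\Div(\rho_j\nabla s_j)|\leq C\rho_j^{3/2}$. The right hand side is thus at most $C\iint\Lambda(\rho_jY_j^2+\rho_j^2z^2)$. We insert \eqref{eq:incr} in the left hand side and sum over $j$:
\[
W_0:=\sum_j\iint\Lambda^2\rho_j^2z^2\leq C(E+F)+C\lambda^{-1}W_0.
\]
So $W_0\leq C(E+F)$ for $\lambda$ large.

For the gradient, we multiply $\mathcal Sz$ by $\rho_j^2z$ and integrate by parts:
\[
\iint\rho_j^2|p|^2=\iint\Big(\rho_j^2\,(z\,\mathcal Sz+qz^2)-2\rho_jz\,\eps\nabla\rho_j\cdot p\Big).
\]
Since $|q|\leq C\Lambda^2$ and $|\eps\nabla\rho_j|\leq C\rho_j$, Young's inequality gives $\iint\rho_j^2|p|^2\leq C(\|\mathcal Sz\|^2+W_0)$. This proves \eqref{eq:W}.

\medskip\noindent\textbf{Step 5. Conclusion.}
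By \eqref{eq:almost} and \eqref{eq:W} we can fix $\lambda$, independent of $\eps$, such that
\[
\iint\Lambda^3e^{2\psi/\eps}\varphi^2\leq\frac E\eps\leq C\int_{1/2}^1\!\int_{\omega_0}\Lambda^3e^{2\psi/\eps}\varphi^2.
\]
The function $\Lambda^3e^{2\psi/\eps}$ is bounded, since $\psi\leq-\Lambda$, and it is at least $e^{-C/\eps}$ for $t\in[\frac23,\frac56]$. The energy inequality $\frac d{dt}\|\varphi(t)\|_2^2\leq C\eps^{-1}\|\varphi(t)\|_2^2$ ends the proof.
\end{proof}

We can now construct the controls. To pass from observability to bounded controls, and then to the nonlinear equation, we follow the method of \cite{FZ,DFGZ}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $Q=(T-1,T)\times\Omega$ and $b=f'(v)$. We fix a ball $\omega_0\Subset\omega$ and take $\eps$ smaller than $\eps_1$, $1/2$ and the distance from $\omega_0$ to $\partial\omega$.

\medskip\noindent\textbf{The linear problem.}
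Let $c=b+\beta$ on $Q$, with $|\beta|\leq\sqrt\eps$. Let $\varphi$ solve $\partial_t\varphi+c\cdot\nabla\varphi+\eps\Delta\varphi=0$ in $Q$, with zero boundary values and $\varphi(T)\in L^2(\Omega)$. The field $-b(T-t,x)$ is $(\eps,L)$-layered on $[0,1]$. After reversing time we apply Proposition~\ref{prop:obs} to $\varphi$, and then Theorem~\ref{th:moser} to $|\varphi|$. This gives
\[
\|\varphi(T-1)\|_2\leq e^{C/\eps}\|\varphi\|_{L^2((T-1,T-1/2)\times\omega_0)}\leq e^{K_1/\eps}\|\varphi\|_{L^1((T-1,T)\times\omega)},
\]
where $K_1>0$ depends only on $\Omega,\omega,L$. A solution of \eqref{eq:lin} with zero boundary values and $w(T-1)=w_1$ satisfies
\[
\int_\Omega w(T)\varphi(T)=\int_\Omega w_1\,\varphi(T-1)+\iint_Qh\varphi.
\]
By the Hahn--Banach theorem there is therefore a control $h$, vanishing outside $\omega$, such that $w(T)=0$ and $\|h\|_\infty\leq e^{K_1/\eps}\|w_1\|_2$.

\medskip\noindent\textbf{The free evolution.}
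Set $K=K_1+2$ and $C_0=C_K+2$. Let $\tilde u$ be the trajectory with initial datum $u_0$ and the boundary values of $v$. On $[T-2,T]$ both $\tilde u$ and $v$ take values in $I_\delta$, and $|\tilde u-v|\leq e^{-K/\eps}$, by Lemma~\ref{lem:absorb} and Proposition~\ref{prop:sync}. We choose $w_1=(\tilde u-v)(T-1)$. The control above then satisfies
\begin{equation}\label{eq:hbound}
\|h\|_\infty\leq|\Omega|^{1/2}e^{-2/\eps}.
\end{equation}
For any $h$ satisfying \eqref{eq:hbound}, we extend the corresponding $w$ by $\tilde u-v$ on $[T-2,T-1]$ and use \eqref{eq:sup} with $s=T-2$. We get $|w|\leq C\eps^{-d}e^{-2/\eps}$ on $Q$. So, for $\eps_0$ small, both $|h|$ and $|w|$ are at most $e^{-1/\eps}$ on $Q$.

\medskip\noindent\textbf{The fixed point.}
Let $\mathcal K=\{y\in L^2(Q):|y|\leq e^{-1/\eps}\}$. For $y\in\mathcal K$ and $\eps_0$ small we have $|c(v+y,v)-b|\leq Ce^{-1/\eps}\leq\sqrt\eps$, because $f$ is $\mathcal C^2$ and $v$ takes values in $I_\delta$. None of the restrictions on $\eps_0$ involves $M$, $T$ or $v$.

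Let $\mathcal F(y)$ be the set of functions $w$ with zero boundary values, $w(T-1)=w_1$ and $w(T)=0$, which solve \eqref{eq:lin} in $Q$ with $c=c(v+y,v)$ and with some $h$ vanishing outside $\omega$ and satisfying \eqref{eq:hbound}. By the two previous steps, $\mathcal F(y)$ is a non empty convex subset of $\mathcal K$.

For fixed $\eps$ these sets are uniformly bounded in $L^2_tH^1_{0}\cap H^1_tH^{-1}$, so they lie in a compact subset of $L^2(Q)$. The graph of $\mathcal F$ is closed. Indeed, if $y_n\to y$ and $w_n\to w$ in $L^2(Q)$ with $w_n\in\mathcal F(y_n)$, then $c(v+y_n,v)w_n\to c(v+y,v)w$ in $L^2(Q)$, a subsequence of the controls converges weakly-$*$, and the traces pass to the limit by the previous bound.

By Kakutani's theorem there exists $w\in\mathcal F(w)$. Since $c(v+w,v)w=f(v+w)-f(v)$, the function equal to $\tilde u$ on $[0,T-1]$ and to $v+w$ on $[T-1,T]$ is the required solution.
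\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:const}]
We first impose the boundary value $k$. By Proposition~\ref{prop:sync}, at some time $t_1\leq C(1+\|u_0\|_\infty)$ we have $|u(t_1)-k|\leq e^{-1/\eps}$.

Pushing a small part of $\Gamma$ outwards, we obtain a smooth connected open set $\widetilde\Omega\supset\Omega$ such that $\partial\Omega\setminus\Gamma\subset\partial\widetilde\Omega$, the set $\omega=\widetilde\Omega\setminus\overline\Omega$ is not empty, and $(f,\widetilde\Omega,\{k\})$ satisfies the escape condition. We extend $u(t_1)$ by $k$ and apply Theorem~\ref{th:main} in $\widetilde\Omega$, on $(t_1,T)$, with $v=k$, $L=1+|f'(k)|$ and $M=|k|+1$. This only requires $T-t_1$ to exceed a fixed constant.

The resulting solution equals $k$ at time $T$. It satisfies $|u-k|\leq e^{-1/\eps}$, by the comparison principle up to time $T-1$ and by Theorem~\ref{th:main} afterwards. Since the source vanishes in $\Omega$, the restriction to $\Omega$ is a trajectory with all the required properties.
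\end{proof}

\section{Proof of the negative result}

\begin{proof}[Proof of Theorem~\ref{th:neg}]
For (b), we test the equation with a fixed non zero function $0\leq\zeta\in\mathcal C^\infty_c(\Omega)$ and let $n\to\infty$. This gives $\alpha\|\zeta\|_1\leq T\|f\|_\infty\|\nabla\zeta\|_1$.

For (a), suppose that $x_0+[0,T]f'(k)\subset\Omega$. Take $R>0$ so small that the closed balls of radius $3R$ centered on this segment are embedded in $\Omega$. Let $\chi$ be smooth and non increasing, equal to $1$ on $(-\infty,R]$ and to $0$ on $[2R,\infty)$.

\medskip\noindent\textbf{Case of boundary values converging to $k$.}
By comparison $u_n\geq k_n$, for some constants $k_n\leq k$ with $k_n\to k$. For $0<\delta<\alpha$ let
\[
y_n=\min(u_n-k_n,\delta)=(u_n-k_n)-(u_n-k_n-\delta)^+,\qquad c_n=c(k_n+y_n,k_n).
\]
We fix $\delta$ so small that $|c_n-f'(k)|\leq R/T$ for large $n$. Then the function
\[
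\zeta(t,x)=\chi\big(|x-x_0-tf'(k)|-Rt/T\big)
\]
satisfies $\partial_t\zeta+c_n\cdot\nabla\zeta\geq0$. From the equation for $u_n-k_n$ we subtract the inequality of Lemma~\ref{lem:kato} for $u_n-k_n-\delta$, and we get
\[
\Big[\int_\Omega y_n\zeta\Big]_0^T\geq\int_0^T\!\!\int_\Omega y_n(\partial_t\zeta+c_n\cdot\nabla\zeta+\eps_n\Delta\zeta)\geq-C\eps_n.
\]
This is impossible, since $y_n(0)=\delta$ and $y_n(T)\to0$.

\medskip\noindent\textbf{Case of a $BV$ bound.}
A subsequence converges to an entropy solution $u$ of the inviscid equation, which belongs to $BV((0,T)\times\Omega_1)$ for all $\Omega_1\Subset\Omega$. Passing to the limit in the weak formulation shows that its traces at $t=0$ and $t=T$ are $k+\alpha$ and $k$.

Let $\mathcal E$ be smooth, with $\mathcal E(0)=0$ and $\mathcal E=1$ outside $(-1,1)$. Set $\mathcal E_\delta(\xi)=\mathcal E((\xi-k)/\delta)$ and $\mathcal Q_\delta(\xi)=\int_k^\xi\mathcal E_\delta'f'$. Then $\|\mathcal E_\delta'\|_{L^1(\R)}$ does not depend on $\delta$, and $\mathcal Q_\delta-f'(k)\mathcal E_\delta\to0$ uniformly as $\delta\to0$.

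By the chain rule in $BV$, \cite[Theorem~3.96]{AFP}, the diffuse part of the measure $\partial_t\mathcal E_\delta(u)+\Div\mathcal Q_\delta(u)$ is $\mathcal E_\delta'(u)$ times that of $\partial_tu+\Div f(u)$, hence zero. On the jump set of $u$, with unit normal $(\nu_t,\nu_x)$ pointing from $u^-$ to $u^+$, this measure has the density
\[
\Theta_\delta=\int_{u^-}^{u^+}\mathcal E_\delta'(\xi)\,\ell(\xi)\,d\xi,\qquad\ell(\xi):=\nu_t+f'(\xi)\cdot\nu_x.
\]
By the Rankine--Hugoniot condition $\ell$ vanishes somewhere between $u^-$ and $u^+$. So $|\Theta_\delta|\leq C|u^+-u^-|$, which is integrable on the jump set. The entropy condition gives $\ell(u^-)\geq0\geq\ell(u^+)$, and therefore
\[
\lim_{\delta\to0}\Theta_\delta=\ell(k)\big(\mathbf 1_{\{u^+\neq k\}}-\mathbf 1_{\{u^-\neq k\}}\big)\geq0.
\]
We test the measure with $\zeta=\chi(|x-x_0-tf'(k)|)$, for which $\partial_t\zeta=-f'(k)\cdot\nabla\zeta$. By dominated convergence,
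\[
-\int_\Omega\zeta(0,x)\,dx=\lim_{\delta\to0}\Big[\int_\Omega\mathcal E_\delta(u)\zeta\Big]_0^T\geq0,
\]
which is again a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AS} D. G. Aronson, J. Serrin, Local behavior of solutions of quasilinear parabolic equations, \emph{Arch. Rational Mech. Anal.} 25 (1967), 81--122.

\bibitem{BP} J. A. B\'arcena-Petisco, Cost of null controllability for parabolic equations with vanishing diffusivity and a transport term, \emph{ESAIM Control Optim. Calc. Var.} 27 (2021), paper 106.

\bibitem{CG} J.-M. Coron, S. Guerrero, Singular optimal control: a linear 1-D parabolic-hyperbolic example, \emph{Asymptot. Anal.} 44 (2005), 237--257.

\bibitem{DP} C. Donadello, V. Perrollaz, Exact controllability to trajectories for entropy solutions to scalar conservation laws in several space dimensions, \emph{C. R. Math. Acad. Sci. Paris} 357 (2019), 263--271.

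\bibitem{DFGZ} A. Doubova, E. Fern\'andez-Cara, M. Gonz\'alez-Burgos, E. Zuazua, On the controllability of parabolic systems with a nonlinear term involving the state and the gradient, \emph{SIAM J. Control Optim.} 41 (2002), 798--819.

\bibitem{DOP} A. Doubova, A. Osses, J.-P. Puel, Exact controllability to trajectories for semilinear heat equations with discontinuous diffusion coefficients, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002), 621--661.

\bibitem{EBBM} F. Et-Tahri, J. A. B\'arcena-Petisco, I. Boutaayamou, L. Maniar, On uniform null controllability of transport-diffusion equations with vanishing viscosity limit, arXiv:2412.16660.

\bibitem{FZ} E. Fern\'andez-Cara, E. Zuazua, Null and approximate controllability for weakly blowing up semilinear heat equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000), 583--616.

\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

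\bibitem{GG} O. Glass, S. Guerrero, On the uniform controllability of the Burgers equation, \emph{SIAM J. Control Optim.} 46 (2007), 1211--1238.

\bibitem{GL} S. Guerrero, G. Lebeau, Singular optimal control for a transport-diffusion equation, \emph{Comm. Partial Differential Equations} 32 (2007), 1813--1836.

\bibitem{KL} K. Koike, V. Laheurte, Uniform null-controllability times for the Coron--Guerrero problems are $2$ and $2+2\sqrt2$, arXiv:2609.35355.

\bibitem{K} S. N. Kruzhkov, First order quasilinear equations in several independent variables, \emph{Mat. Sb.} 81 (1970), 228--255.

\bibitem{La} V. Laheurte, Cost of controllability of the Burgers' equation linearized at a steady shock in the vanishing viscosity limit, arXiv:2411.12267.

\bibitem{LL} C. Laurent, M. L\'eautaud, On uniform observability of gradient flows in the vanishing viscosity limit, \emph{J. \'Ec. polytech. Math.} 8 (2021), 439--506.

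\bibitem{Le} M. L\'eautaud, Uniform controllability of scalar conservation laws in the vanishing viscosity limit, \emph{SIAM J. Control Optim.} 50 (2012), 1661--1699.

\bibitem{LR} J. Le Rousseau, L. Robbiano, Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces, \emph{Invent. Math.} 183 (2011), 245--336.

\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\end{thebibliography}

\end{document}
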